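# The sharp Hölder threshold for uniqueness of viscosity solutions of uniformly elliptic equations, nonlocal and local

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider fully nonlinear uniformly elliptic equations of order $\sigma\in(1,2)$ whose kernels are $C^\theta$ in $x$. We prove the comparison principle for $\theta>1-1/\sigma$. For every $\theta<1-1/\sigma$, in every dimension, we construct a Dirichlet problem with a continuum of viscosity solutions. We also treat $\sigma=2$. For every $\theta<1/2$ there is a uniformly elliptic equation $F(x,D^2u)=0$, of class $C^\theta$ in $x$, whose Dirichlet problem has a continuum of viscosity solutions. Thus continuity in $x$ does not imply uniqueness, and the Ishii–Lions exponent $1/2$ is optimal.

## 1. Introduction

### Setting

Fix $\sigma\in(1,2]$ and write $\delta u(x,z)=u(x+z)+u(x-z)-2u(x)$. We use one notation for both kinds of equation.

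* If $\sigma<2$, let $d\nu=|z|^{-d-\sigma}dz$ and let $\mathcal X$ be the even functions in $L^1(\nu)$. Put $J_xu=\delta u(x,\cdot)$ and $\langle k,M\rangle=\int kM\,d\nu$ for bounded even $k$. Solutions are assumed integrable against $(1+|x|)^{-d-\sigma}$.
* If $\sigma=2$, let $\mathcal X$ be the symmetric matrices. Put $J_xu=D^2u(x)$ and $\langle k,M\rangle=\operatorname{tr}(kM)$.

In both cases set
$$\operatorname{tr}M=\langle1,M\rangle,\qquad P(M)=\operatorname{tr}M^+=\sup_{0\le k\le1}\langle k,M\rangle,\qquad\|M\|=P(M)+P(-M).$$
The functional $P$ is subadditive. The operator $\Delta_\sigma u(x)=\operatorname{tr}J_xu$ is a positive multiple of $-(-\Delta)^{\sigma/2}$. We study
$$\mathcal Iu=\inf_a\sup_b\{L_{ab}u+f_{ab}\},\qquad L_{ab}u(x)=\langle k_{ab}(x),J_xu\rangle+g_{ab}(x)\cdot\nabla u-c_{ab}(x)u .$$

**Hypothesis $(H_\theta)$.** The function $\mathcal I0$ is finite. Locally in $x$, and uniformly in $a,b$:

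* $0<\lambda\le k_{ab}\le\Lambda$ and $\|k_{ab}(x)-k_{ab}(y)\|_\infty\le C|x-y|^\theta$;
* $g_{ab}$ and $c_{ab}\ge0$ are bounded;
* $g_{ab},c_{ab},f_{ab}$ are equicontinuous.

The costs $f_{ab}$ need not be bounded in $(a,b)$. This freedom is already needed to represent a general uniformly elliptic $F(D^2u)$. Viscosity solutions are understood as in [CS].

### Previous results

Biswas and Khan [BK] prove uniqueness for the nonlocal ergodic Bellman equation by showing that its solutions are classical. They note that this approach does not work for Isaacs equations. What is missing is a comparison principle for $x$-dependent kernels, which [CLLT] describes as one of the most important open questions in the field.

For uniformly elliptic equations, Mou and Święch [MS] proved uniqueness for Lipschitz kernels when $\sigma<3/2$. The best result I know is due to Guillen, Mou and Święch [GMS, Corollary 7.7]. It requires $\theta>\sigma-1$ and uses $C^1$ regularity. The comparison principle of [CLLT] requires a superlinear coercive gradient term.

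For $\sigma=2$, Ishii and Lions [IL] proved uniqueness for $\theta>1/2$. Trudinger [T] reached $1/2-\varepsilon$, where $\varepsilon$ depends on the dimension and the ellipticity constants. See also [JS], and [Kr] for another proof and the history. Nadirashvili's counterexample [N] has discontinuous coefficients. I know of no earlier counterexample, local or nonlocal, with uniformly elliptic equicontinuous coefficients.

### New results

**Theorem A (comparison).** *Let $1<\sigma<2$, and let $(H_\theta)$ hold in an open set $\Omega$ with $\theta>1-1/\sigma$. Let $u$ be upper semicontinuous and $v$ lower semicontinuous, with $\mathcal Iu\ge\ell$ and $\mathcal Iv\le0$ in $\Omega$ for a constant $\ell$. Then, in the viscosity sense,*
$$\sup_{a,b}L_{ab}(u-v)\ge\ell\quad\text{in }\Omega .$$
*In particular, if $\ell=0$, $\Omega$ is bounded, and $u\le v$ outside $\Omega$, then $u\le v$ everywhere. The same conclusions hold for $\theta=1-1/\sigma$ if $u$ or $v$ is in $C^1(\Omega)$.*

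When the costs are bounded, bounded continuous solutions are $C^1$ by [BK, Theorem 5.1]. They are therefore unique at the endpoint too.

**Corollary (ergodic Isaacs equation).** *Let $1<\sigma<2$, and let $(H_\theta)$ hold in $\mathbb R^d$ with $\theta>1-1/\sigma$ and $c_{ab}=0$. Suppose $V\in C^2$ tends to $+\infty$ and $\sup_{a,b}L_{ab}V<0$ outside a compact set. Then $\mathcal Iu=\ell$ has at most one solution $(u,\ell)$ with $u$ continuous, $u=o(V)$ and $u(0)=0$.*

**Theorem B (non-uniqueness).** *Assume one of the following:*

1. *$1<\sigma<2$, $d\ge1$, and $0<\theta<1-1/\sigma$;*
2. *$\sigma=2$, $d=2q^2$ for an integer $q\ge3$, and $0<\theta<\frac{q-2}{2q-3}$.*

*Then there is an operator $\mathcal Iu(x)=F(x,J_xu)$ satisfying $(H_\theta)$, with $g_{ab}=0$ and $c_{ab}=0$, such that*
$$\mathcal Iu=0\ \text{ in }B_1,\qquad u=0\ \text{ outside }B_1$$
*has a continuum of continuous viscosity solutions. On $\overline B_1$ the operator satisfies*
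$$\operatorname{tr}N\le F(x,M+N)-F(x,M)\le C\operatorname{tr}N\quad(N\ge0),$$
$$|F(x,M)-F(y,M)|\le C|x-y|^\theta(1+\|M\|).$$
*There is also such an operator on a flat torus for which $\mathcal Iu=\ell$ is solvable for a whole interval of constants $\ell$.*

Case 2 gives every $\theta<1/3$ in $\mathbb R^{18}$, and every $\theta<1/2$ in a suitable dimension.

The construction also gives a nonlocal counterpart of the singular solutions of Nadirashvili and Vlăduţ [NV], even on the line.

**Theorem C.** *Let $1<\beta<\sigma<2$, $d\ge1$ and $0<\varepsilon<1$. Some translation-invariant uniformly elliptic equation of order $\sigma$ has a viscosity solution that is not $C^{\beta'}$, for any $\beta'>\beta$, at any point of an interior compact set of dimension at least $d-\varepsilon$.*

Three questions are not settled here. The costs in Theorem B are unbounded in $(a,b)$, and I do not know whether bounding them lowers the threshold. The endpoint for merely semicontinuous functions remains open, as does the least dimension for $\sigma=2$.

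**Idea of Theorem B.** We construct a function $U$ that oscillates so strongly on a Cantor set $K$ that no test function touches it there. The set $K$ is large enough to carry a potential $w$ that is smoother than $U$. When $\theta<1-1/\sigma$, the dependence on $x$ lets us arrange that $\mathcal I(U+\tau w)=\tau\Delta_\sigma w$ off $K$. The viscosity definition then cannot detect the charge of $w$.

## 2. Proof of Theorem A

We combine coupling of Lévy measures, as in [GMS], with the concave penalty of [IL, BCI]. The coupling is radial monotone rearrangement. The exponent $1-1/\sigma$ also occurs in pathwise uniqueness for equations driven by one-sided stable noise [LM].

**Lemma 1.** *Let $k_1,k_2:B_R\to[\lambda/2,\Lambda]$ satisfy $|k_1-k_2|\le\omega\le\lambda/4$. There is a map $T:B_R\to B_R$ pushing $k_1\nu$ to $k_2\nu$, with $|Tz-z|\le C(\lambda,\sigma)\,\omega|z|$.*

*Proof.* For a unit vector $e$, the function $G_i(r)=\int_r^Rk_i(te)t^{-1-\sigma}dt$ is a decreasing bijection from $(0,R)$ to $(0,\infty)$. Define $T(re)=r'e$ by $G_2(r')=G_1(r)$. Polar coordinates give the push-forward property. Moreover,
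$$\tfrac\lambda2|r'^{-\sigma}-r^{-\sigma}|\le\sigma|G_2(r')-G_2(r)|=\sigma|G_1(r)-G_2(r)|\le\omega r^{-\sigma},$$
which gives the bound. ∎

### The doubling inequality

Suppose $\psi\in C^2$ and $u-v-\psi$ has a strict maximum, equal to $0$, at the origin over $\overline B_{2R}\subset\Omega$. Define
$$\begin{aligned}E(x,y)=\sup_{a,b}\Big\{&\int_{B_R}k_{ab}(x)J_x\psi\,d\nu+\int_{B_R^c}\big(k_{ab}(x)J_xu-k_{ab}(y)J_yv\big)d\nu\\&+g_{ab}(x)\cdot\nabla\psi(x)-c_{ab}(x)u(x)+c_{ab}(y)v(y)+f_{ab}(x)-f_{ab}(y)\Big\}.\end{aligned}$$
We must prove $E(0,0)\ge\ell$. Shrinking $R$ can only decrease $E(0,0)$, so we may take $R$ small.

For a penalty $\phi\ge0$ with $\phi(0)=0$, let $(x,y)$ maximize
$$u(x)-v(y)-\psi(x)-\phi(x-y)$$
over $\overline B_{2R}\times\overline B_{2R}$, and put $h=x-y$.

Along any sequence of penalties for which $h\to0$, strictness and semicontinuity give $x,y\to0$, $u(x)\to u(0)$ and $v(y)\to v(0)$. Translations are continuous in the weighted $L^1$ space, so $E(x,y)\to E(0,0)$.

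Suppose now that $x,y\in B_R$ and that $\phi$ is $C^2$ near $h$. Suppose also that, for some $A>0$ and some small $t\ge|h|$,
$$\delta\phi(h,\zeta)\le CA\min(|\zeta|^2/t,|\zeta|)\qquad(|\zeta|\le2R).\tag{2.1}$$

Both viscosity inequalities then hold classically, with $J_xu,J_yv\in L^1(\nu)$ and with gradients $\nabla\phi(h)+\nabla\psi(x)$ and $\nabla\phi(h)$. This is the argument of [CS, Lemma 3.3]. Replace $u$ by its test function on $B_\epsilon(x)$. As $\epsilon\downarrow0$, the second differences decrease to $J_xu$. Ellipticity and the subsolution inequality bound them in $L^1(\nu)$, so they converge there. The argument for $v$ is the same.

Comparing $(x,y)$ with $(x+z,y+z')$ and $(x-z,y-z')$ gives
$$\delta u(x,z)-\delta v(y,z')\le\delta\psi(x,z)+\delta\phi(h,z-z')\qquad(z,z'\in B_R).\tag{2.2}$$
Let $\mathcal C\subset B_R$ be measurable. Apply Lemma 1 with $\omega=Ct^\theta$ to
$$k_1=k_{ab}(x)-\tfrac\lambda21_{\mathcal C},\qquad k_2=k_{ab}(y)-\tfrac\lambda21_{\mathcal C}.$$
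Integrate (2.2) with $z'=Tz$ against $k_1\nu$, and with $z'=-z$ against $\frac\lambda21_{\mathcal C}\nu$. Since $1<\sigma<2$,
$$\int\min(\omega^2|z|^2/t,\omega|z|)\,d\nu=C\omega^\sigma t^{1-\sigma}.$$
Subtracting the viscosity inequalities therefore yields
$$\ell\le E(x,y)+\varpi(|h|)|\nabla\phi(h)|+CAt^{\theta\sigma+1-\sigma}+\frac\lambda2\int_{\mathcal C}\delta\phi(h,2z)\,d\nu,\tag{2.3}$$
where $\varpi$ is the modulus of continuity of the drifts.

### Step 1: a Lipschitz bound

Fix $0<\kappa<(\sigma-1)/d$, and take $R$ so small that $(1+\kappa)(4R)^\kappa\le1/2$. Use
$$\phi(h)=A(|h|-|h|^{1+\kappa}).$$
As $A\to\infty$, the maximizers satisfy $h\to0$. Suppose $t=|h|>0$ along a sequence. Then (2.1) holds and $|\nabla\phi(h)|\le A$. Choose
$$\mathcal C=\{z:|z|\le t/4,\ |z^\perp|\le t^\kappa|z|\},$$
where $z^\perp$ is the component orthogonal to $h$.

Let $z\in\mathcal C$ and $h'\in[h-2z,h+2z]$. Then $t/2\le|h'|\le3t/2$, and the component of $z$ orthogonal to $h'$ has length at most $2t^\kappa|z|$. Hence, for small $t$,
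$$D^2\phi(h')[z,z]\le A(-ct^{\kappa-1}+Ct^{2\kappa-1})|z|^2\le-c'At^{\kappa-1}|z|^2 .$$
Since $\int_{\mathcal C}|z|^2d\nu\ge ct^{\kappa(d-1)+2-\sigma}$, the last term in (2.3) is at most $-cAt^{1-\sigma+\kappa d}$. This exponent is negative and all other terms are $O(A)$, a contradiction.

Thus $h=0$ for some $A$, and so
$$u(x)-v(y)-\psi(x)\le A|x-y|\qquad(x,y\in\overline B_{2R}).\tag{2.4}$$

### Step 2: conclusion

Fix this $A$ and use $\phi(h)=3A(\sqrt{t^2+|h|^2}-t)$. At a maximizer, (2.4) gives $\phi(h)\le A|h|$, hence $|h|\le t$. Also (2.1) holds and $|\nabla\phi|\le3A$. Take $\mathcal C=\emptyset$ in (2.3) and let $t\to0$. Since $\theta\sigma+1-\sigma>0$, we get $E(0,0)\ge\ell$.

At the endpoint, suppose $v$ is $C^1$ and put $p=\nabla v(0)$. If instead $u$ is $C^1$, put $p=\nabla(u-\psi)(0)$. For any $A>0$, after shrinking $R$, (2.4) holds with $p\cdot(x-y)$ added on the right. Add $p\cdot h$ to the penalty. This affects neither $\delta\phi$ nor the convergence of the maximizers. We obtain $\ell\le E(0,0)+CA$ with $C$ independent of $R$ and $A$. Now let $A\to0$.

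Finally, suppose $\ell=0$ and $w=u-v$ attains its global maximum at $x_0\in\Omega$, with $c_{ab}w(x_0)\ge0$. Testing with a constant gives $\int_{B_R^c}J_{x_0}w\,d\nu\ge0$ for all small $R$. Thus $w=w(x_0)$ almost everywhere. This excludes a positive maximum in the Dirichlet problem. ∎

**Proof of the Corollary.** Take two solutions with $\ell=\ell_1-\ell_2\ge0$, and put $w=u_1-u_2$. At a maximum point $x_\epsilon$ of $w-\epsilon V$, Theorem A gives
$$\ell\le\epsilon\sup_{a,b}L_{ab}V(x_\epsilon).$$
So the points $x_\epsilon$ stay in a compact set, and $\ell=0$. Any limit point is a global maximum of $w$. By the preceding paragraph, $w$ is constant. ∎

## 3. From a singular profile to non-uniqueness

Given a compact set $K$, a function $U$ and an exponent $\beta$, write
$$\rho(x)=\min(1,\operatorname{dist}(x,K)),\qquad n(x)=\rho(x)^{\beta-\sigma},\qquad J_x=J_xU .$$

**Proposition 2.** *Let $1<\beta<\sigma$ and $0<\varepsilon<1$. If $\sigma<2$, let $d\ge1$. If $\sigma=2$, let $d=2q^2$ with $q\ge3$ and $\beta>q/(q-1)$. There are a compact set $K\subset B_1$ and a function $U\in C_c(B_1)$, smooth off $K$, with the following properties.*

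* **(U1)** *For $x\notin K$, $\|J_x\|\le Cn(x)$. If $|x-y|\le\rho(x)/2$, then $\|J_x-J_y\|\le Cn(x)|x-y|/\rho(x)$.*
* **(U2)** *For all $x,y\notin K$ in a fixed neighbourhood of $K$,*
$$P(\pm J_x)\ge cn(x),\qquad|\operatorname{tr}(J_x-J_y)|\le CP(J_x-J_y).$$
* **(U3)** *For $x\in K$ and both signs, $\limsup_{z\to0}\pm\delta U(x,z)/|z|^\beta>0$.*
* **(U4)** *$K$ carries a probability measure $m$ with $m(B_t(x))\le Ct^{d-\varepsilon}$ for all $x,t$.*

*The same properties hold for the periodic extension of $U$ on $\mathbb T=\mathbb R^d/4\mathbb Z^d$.*

We prove this in Sections 4 and 5.

**Proof of Theorem C.** Set
$$F_0(M)=\inf_y\{\operatorname{tr}(M-J_y)+CP(M-J_y)\},$$
where $y$ ranges over the points in (U2). By (U2), $F_0(J_x)=0$ at these points. So $F_0$ is finite and uniformly elliptic. By (U3), no $C^2$ function touches $U$ on $K$ from either side. Hence $U$ is a viscosity solution near $K$. The remaining claims follow from (U3) and (U4). ∎

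Extending an operator from a prescribed set of Hessians is standard; see [NV, Ch]. The next lemma is the step that uses dependence on $x$.

Put $\alpha=\theta/(1-\theta)$. The assumptions of Theorem B say exactly that we can choose $\beta$ as in Proposition 2 with
$$\varepsilon:=\sigma-\beta-\alpha>0 .$$
Take the corresponding $U$ and $K$, and let $\Omega$ be $B_1$ or $\mathbb T$. Fix $\rho_0<1$ so small that $\{\rho\le\rho_0\}\subset\Omega$, that (U2) holds there, and that $\rho_0^\alpha\le c/2$ for the constant $c$ in (U2).

Call $(y,Y)\in(\Omega\setminus K)\times\mathcal X$ *admissible* if $|\operatorname{tr}Y|\le1$ and
$$\|Y\|\le\rho(y)^\alpha n(y)\quad\text{whenever }\rho(y)<\rho_0 .$$
Define
$$F(x,M)=\inf_{(y,Y)\text{ admissible}}\Big\{\operatorname{tr}(M-J_y)+\Gamma P(M-J_y-Y)+\Gamma|x-y|^\theta(1+P(M))\Big\}.\tag{3.1}$$

**Lemma 3.** *If $\Gamma$ is large enough, then $F(x,J_x+X)=\operatorname{tr}X$ for every admissible $(x,X)$.*

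*Proof.* The choice $(y,Y)=(x,X)$ gives the upper bound. For the lower bound, fix an admissible $(y,Y)$ and put
$$M=J_x+X,\qquad Z=M-J_y-Y,\qquad W=1+P(M),\qquad h=|x-y|.$$
It suffices to show
$$\operatorname{tr}(J_y-J_x)\le C\big(P(Z)+h^\theta W\big).\tag{3.2}$$

Every admissible pair satisfies $n(y)\le C(1+P(\pm(J_y+Y)))$ for both signs. This follows from (U2) if $\rho(y)<\rho_0$, and is trivial otherwise. In particular $n(x)\le CW$. Then (U1) gives $P(-M)=P(M)-\operatorname{tr}M\le CW$. Since $-(J_y+Y)=Z-M$, we obtain
$$n(x)+n(y)\le C(P(Z)+W).\tag{3.3}$$

*Case 1: $3h^{1-\theta}\ge\rho_0$.* Here $h$ is bounded below, and (3.2) follows from (U1) and (3.3).

*Case 2: $\rho(x)\ge2h^{1-\theta}$.* Here $h\le\rho(x)/2$ and $h/\rho(x)\le h^\theta$. So (U1) bounds the left side of (3.2) by $Ch^\theta n(x)\le Ch^\theta W$.

*Case 3: neither holds.* Then $\rho(x),\rho(y)\le3h^{1-\theta}<\rho_0$. Since $\alpha(1-\theta)=\theta$, admissibility gives
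$$\|X\|+\|Y\|\le Ch^\theta(n(x)+n(y)).$$
By (U2),
$$\operatorname{tr}(J_y-J_x)\le CP(J_x-J_y)\le C\big(P(Z)+\|X\|+\|Y\|\big).$$
Now (3.3) gives (3.2). ∎

**Proof of Theorem B.** Write both occurrences of $P$ in (3.1) as suprema. This puts $F$ in Isaacs form, with $a=(y,Y)$, $b=(k,k')$, $0\le k,k'\le1$, and
$$k_{ab}(x)=1+\Gamma k+\Gamma|x-y|^\theta k',\qquad f_{ab}(x)=\Gamma|x-y|^\theta-\operatorname{tr}J_y-\Gamma\langle k,J_y+Y\rangle .$$
Lemma 3 shows that $F$ is finite somewhere, hence everywhere. So $(H_\theta)$ and the two displayed properties of $F$ hold.

Let
$$w_0(x)=\int|x-y|^{\sigma-d}\,dm(y),\qquad\gamma=\sigma-\varepsilon=\beta+\alpha .$$
By (U4), $w_0$ is continuous, and it is smooth off $K$. Since $d\ne\sigma$, we have $\Delta_\sigma w_0=c_0m$ in distributions, with $c_0\neq0$. We claim that
$$|\delta w_0(x,z)|\le C\min\big(|z|^\gamma,\ |z|^2\rho(x)^{\gamma-2}\big).\tag{3.4}$$
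By (U4), the region $|x-y|\le2|z|$ contributes $O(|z|^\gamma)$. It contributes nothing if $2|z|<\rho(x)$. By Taylor's formula and (U4), the rest contributes at most
$$C|z|^2\int_{|x-y|>2|z|}|x-y|^{\sigma-d-2}dm(y)\le C|z|^2\max(|z|,\rho(x))^{\gamma-2}.$$
This proves (3.4). Consequently $\|J_xw_0\|\le C\rho(x)^{\gamma-\sigma}=C\rho(x)^\alpha n(x)$.

For $\Omega=B_1$, let $w$ be $w_0$ minus its Poisson integral for $\Delta_\sigma$ in $B_1$. Then $w$ is continuous and vanishes outside $B_1$. The difference $w-w_0$ is smooth in $B_1$. Also $\Delta_\sigma w=c_0m$ there, so $w\not\equiv0$.

For small $|\tau|$, the pair $(x,\tau J_xw)$ is admissible at every $x\in B_1\setminus K$. By Lemma 3,
$$u_\tau=U+\tau w$$
solves $\mathcal Iu_\tau=0$ classically in $B_1\setminus K$. Since $\gamma>\beta$, (3.4) shows that $u_\tau$ still satisfies (U3). No $C^2$ function touches it on $K$. Thus every such $u_\tau$ is a viscosity solution, and it vanishes outside $B_1$.

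On $\mathbb T$, let $w$ be a periodic solution of $\Delta_\sigma w=c_0(m-4^{-d})$. It is smooth off $K$, and $w-w_0$ is smooth near $K$. The same argument gives $\mathcal I(U+\tau w)=-4^{-d}c_0\tau$ for all small $|\tau|$. ∎

## 4. Proof of Proposition 2 for $\sigma<2$

Fix $\varphi\in C_c^\infty(B_{1/8}(e_1/2))$ taking both signs. For small $r<1/96$, let $\mathcal A=4r\mathbb Z^d\cap B_{1/32}$. Define $U$ and the compact set $K$ by
$$U=\varphi+V,\qquad V(x)=r^\beta\sum_{p\in\mathcal A}U\Big(\frac{x-p}r\Big),\qquad K=\bigcup_{p\in\mathcal A}(p+rK).$$
Both $K$ and $\operatorname{supp}V$ lie in $\overline B_{1/24}$. Since $\#\mathcal A\asymp r^{-d}$, the uniform self-similar measure satisfies (U4) once $r$ is small.

The function $U$ is a sum of translates of the functions $r^{j\beta}\varphi(\cdot/r^j)$, with disjoint supports. Hence
$$U\in C^{1,\beta-1},\qquad|D^iU|\le C\rho^{\beta-i}\ \ (i=2,3),\qquad\|V\|_{C^1}=O(r^{\beta-1}).$$
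It follows that
$$|\delta U(x,z)|\le C\min(|z|^\beta,|z|^2\rho^{\beta-2}),\qquad|\nabla_x\delta U(x,z)|\le C\min(|z|^{\beta-1},|z|^2\rho^{\beta-3}).$$
Integration against $\nu$ gives (U1).

**A region where both signs occur.** Put $B_*=B_{1/16}$ and $E=B_{1/4}(e_1/2)$. For $x\in B_*$, the support of $\varphi(x+\cdot)$ lies in $E$, and
$$\delta U(x,z)=\varphi(x+z)-2V(x)\qquad(z\in E).\tag{4.1}$$
For $x,y\in B_*$, the function $\varphi(x+\cdot)-\varphi(y+\cdot)$ has integral zero. Its $L^1$ norm is at least $c|x-y|$. This follows by compactness, because $\varphi$ has no period and no identically vanishing directional derivative. Thus, fixing $r$ small enough,
$$\int_E(\pm J_x)^+d\nu\ge c,\qquad\int_E(J_x-J_y)^+d\nu\ge c|x-y|\qquad(x,y\in B_*).\tag{4.2}$$
From now on, constants may depend on $r$.

**Rescaling.** For $x\in B_*$, set $x_0=x$. If $x_i\in p+rB_*$ with $p\in\mathcal A$, set $x_{i+1}=(x_i-p)/r$. Otherwise stop. The separation of $\mathcal A$ gives
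$$\delta U(x_i,rz)=r^\beta\delta U(x_{i+1},z)\quad(|z|\le1),\qquad\rho(x_i)=r\rho(x_{i+1}).\tag{4.3}$$

For $x\in K$ the sequence never stops, and (4.1) and (4.3) give (U3). For $x\notin K$ it stops at a point where $\rho\ge r/48$. Then (4.2) and (4.3) give
$$\int_{B_1}(\pm J_x)^+d\nu\ge cn(x).\tag{4.4}$$
This is the first half of (U2).

**Differences.** Let $x,y\in B_*\setminus K$. Let $j$ be the last index for which both $x_j$ and $y_j$ exist. Put $D_i=J_{x_i}-J_{y_i}$ and $\Theta=r^{\beta-\sigma}$. By (4.3),
$$\|D_0\|=\int_{|z|>1}|D_0|\,d\nu+\sum_{i<j}\Theta^i\int_{r<|z|<1}|D_i|\,d\nu+\Theta^j\int_{B_1}|D_j|\,d\nu .\tag{4.5}$$
The same identity holds for $P(D_0)$, with positive parts in place of absolute values.

Since $U$ is Lipschitz, (4.2) gives
$$\int_{|z|>r}|D_i|\,d\nu\le C|x_i-y_i|\le C\int_ED_i^+\,d\nu .$$
This controls every term of (4.5) except the last.

For the last term, one of the two sequences stops at $j$. Say $\rho(y_j)\ge r/48$; the other case uses the other sign in (4.4). If $|x_j-y_j|\le r/96$, then (U1) and (4.2) give $\|D_j\|\le C\int_ED_j^+d\nu$. Otherwise $\int_ED_j^+d\nu\ge c$. Using $\|J_{y_j}\|\le C$ and (4.4), we then get
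$$\|D_j\|\le Cn(x_j)\le C\int_{B_1}J_{x_j}^+\,d\nu\le C\Big(1+\int_{B_1}D_j^+\,d\nu\Big)\le C\int_{B_1}D_j^+\,d\nu .$$
Summing gives $\|J_x-J_y\|\le CP(J_x-J_y)$, which completes (U2).

For $x\in B_*$, periodic extension changes $J_x$ only on $|z|>1$. There we used only the Lipschitz bound. The estimates proving (U1) are also unchanged, so the proposition holds on $\mathbb T$. ∎

## 5. Proof of Proposition 2 for $\sigma=2$

Split $\mathbb R^d$ into $q$ blocks of dimension $2q$. At each generation, the Hessian of a harmonic cubic in one block records the position of the point. This lets us insert bumps that are very thin in all the other blocks. The next generation uses the next block. Chu [Ch] also inserts localized profiles into a harmonic cubic, to construct $C^{1,1}$ solutions.

We use two elementary facts. First, $P(M)$ is at least $P$ of any principal submatrix of $M$. Second, a traceless matrix satisfies $P(\pm M)=\|M\|/2$.

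### 5.1 The bump

Write $\zeta=(a,a')\in\mathbb R^{2q}\times\mathbb R^{d-2q}$, with $a=(a_+,a_-)\in\mathbb R^q\times\mathbb R^q$. For a symmetric $2q\times2q$ matrix, let $\operatorname{tr}_\pm$ be the traces of its two diagonal blocks. Put
$$M_0=\operatorname{diag}(I_q,-I_q),\qquad H_2(a)=\tfrac12\,a\cdot M_0a,\qquad\mathcal S=\{\operatorname{tr}_+=\operatorname{tr}_-=0\}.$$

There is a homogeneous cubic $H_3$, affine in $a'$, such that $D_a^2H_3(\zeta)=L\zeta$ for an injective linear map $L:\mathbb R^d\to\mathcal S$. To construct it, note that
$$h(b)=\tfrac{q-1}3b_1^3-b_1(b_2^2+\dots+b_q^2)$$
is harmonic and $b\mapsto D^2h(b)$ is injective. Take
$$H_3=h(a_+)+h(a_-)+\tfrac12\,a\cdot N(a')a,$$
where $N$ is a linear injection into a complement, in $\mathcal S$, of the Hessians of the first two terms. Such an $N$ exists because $\dim\mathcal S=2q^2+q-2\ge d$.

**Lemma 4.** *After multiplying $H_3$ by a small positive constant, there are $\Phi\in C_c^\infty(B_1)$ and $\eta,c>0$ such that $\Phi=H_2+H_3$ on $B_{6\eta}$ and*
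$$P\big(\pm(D_a^2\Phi(\zeta)-D_a^2\Phi(\zeta'))\big)\ge c\qquad(|\zeta|\le3\eta,\ |\zeta'|\ge6\eta).\tag{5.1}$$

*Proof.* Put $t=|\zeta|$. Choose a smooth $g>0$ on $(0,\infty)$ with $g=1$ for $t\ge1/2$, such that $p=tg'/g$ satisfies
$$0\le p\le\tfrac32,\qquad|tp'|\le1,\qquad p=\tfrac32\ \text{ for small }t .$$
Direct differentiation gives
$$\frac{\operatorname{tr}_+D_a^2(gH_2)}g=q+2p\frac{|a_+|^2}{t^2}+\frac{H_2}{t^2}\Big(qp+(p^2-2p+tp')\frac{|a_+|^2}{t^2}\Big).$$
Since $|H_2|\le t^2/2$ and $|p^2-2p|\le2p$, this is at least $q/4-1/2>0$. By symmetry, $\operatorname{tr}_-D_a^2(gH_2)<0$.

Take $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$, and set
$$\Phi=H_2-(1-\chi(\zeta/t_0))\,gH_2+\chi H_3 .$$
We check that $D_a^2\Phi(\zeta)-M_0$ is indefinite for every $\zeta\ne0$.

* For $t\ge1/2$, it equals $-M_0+D_a^2(\chi H_3)$. This is indefinite once $H_3$ is small.
* For $t_0\le t\le1/2$, its two partial traces have opposite signs.
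* For $0<t<t_0$, it equals $L\zeta+O(t^{3/2})$, uniformly in $t_0$. This is indefinite once $t_0$ is small.

For $|\zeta'|\ge t_0/2$, compactness now gives (5.1) if $\eta<t_0/12$ is small enough. For $6\eta\le|\zeta'|<t_0/2$, the difference in (5.1) is the traceless matrix $L(\zeta-\zeta')$, and $|\zeta-\zeta'|\ge3\eta$. ∎

### 5.2 The cells

Let $s>0$ be small, and put
$$r=(\eta s^{q-1})^{1/q},\qquad\mu=r^\beta .$$
Since $q/(q-1)<\beta<2$,
$$\mu/s\to0\quad\text{and}\quad s^2/\mu\to0\qquad\text{as }s\to0.\tag{5.2}$$
Below, $o(\cdot)$ and $O(\cdot)$ refer to $s\to0$ and are uniform over all cells. The constant $c$ is independent of $s$. The constants in $C$ and $\asymp$ may depend on $s$, which is fixed at the end.

Index the blocks modulo $q$, and let $D_j^2$ be the Hessian in block $j$. Let $\Phi_j$ and $L_j$ be $\Phi$ and $L$ with the blocks cyclically permuted, so that block $j$ plays the role of $a$.

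Let $T_j$ multiply block $j$ by $\eta$ and all other blocks by $s$. Put $S_0=I$ and $S_{j+1}=S_jT_j$. Then $S_{j+q}=r^qS_j$.

A *cell* $Q$ of generation $j$ with centre $x_Q$ has coordinate $\zeta_Q(x)=S_j^{-1}(x-x_Q)$. It is the set $\{|\zeta_Q|<1\}$, and its *core* is $\{|\zeta_Q|<6\eta\}$. Attach to it the function
$$U_Q=\mu^j\,\Phi_j\circ\zeta_Q .$$
If $S_j$ scales block $j$ by $s_j$, then $D_j^2U_Q=\Theta_j(D_j^2\Phi_j)\circ\zeta_Q$, where
$$\Theta_j=\mu^js_j^{-2}\asymp r^{j(\beta-2)}.$$

We construct the cells inductively, each inside the core of its parent. The only cell of generation $0$ is $B_1$.

Given $Q$ of generation $j$, let $U^Q$ be the sum of the functions attached to $Q$ and its ancestors. On the core of $Q$, this is a harmonic polynomial of degree at most three. Only generations $j-lq$, $l\ge0$, contribute to $D_j^2U^Q$, because the other summands are affine in block $j$. Their weights are $r^{lq(2-\beta)}\Theta_j$. Their coordinates are $r^{lq}\zeta_Q$ plus a constant of length less than $1$. Therefore, on the core,
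$$D_j^2U^Q=\Theta_j\big(A_jM_0+A_j'L_j(\zeta_Q-\xi_Q)\big).\tag{5.3}$$
Here $A_j,A_j'=1+o(1)$ depend only on $j$, and $\xi_Q=o(1)$ is a vector determined by this identity.

Centre the children of $Q$ at the points where $\zeta_Q=\xi_Q+p$, with
$$p\in\mathcal A_j=\{p\in4s\mathbb Z^d:\ |p|\le\eta,\ \text{block }j\text{ of }p\text{ is zero}\}.$$
For small $s$, the children are disjoint and their closures lie in $\{|\zeta_Q|<3\eta\}$. Define
$$U=\sum_QU_Q,\qquad K=\bigcap_j\ \bigcup_{Q\text{ of generation }j}\overline Q .$$
Then $U\in C_c(B_1)$, and $U$ is smooth off $K$.

We need two estimates on the Hessian in block $j$.

**Earlier generations.** At every point,
$$\sum_{Q\text{ of generation}<j}|D_j^2U_Q|=o(\Theta_j).\tag{5.4}$$
Indeed, generation $i$ contributes $O(h_i)$, where $h_i$ is $\mu^i$ divided by the square of the factor of $S_i$ on block $j$. We have
$$h_j=\Theta_j,\qquad h_i=(s^2/\mu)h_{i+1}\ \ (j-q<i<j),\qquad h_{i-q}=r^{q(2-\beta)}h_i .$$
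So (5.4) follows from (5.2).

**The next generation.** Put $\omega=\zeta_Q-\xi_Q$. The children of $Q$ contribute $\mu^jV_j(\omega)$, where
$$V_j(\omega)=\mu\sum_{p\in\mathcal A_j}\Phi_{j+1}\big(T_j^{-1}(\omega-p)\big).$$
This function depends only on $j$ modulo $q$, and not on $Q$. Derivatives in block $j$ cost only a factor $1/\eta$. Thus
$$\|D_j^2V_j\|_\infty+\operatorname{Lip}(D_j^2V_j)=O(\mu/s)=o(1).\tag{5.5}$$

### 5.3 Verification

**(U4).** The cells of generation $j$ are disjoint, with diameter $\asymp r^j$ and volume $\asymp r^{jd}$. Each has $N\ge cs^{-(d-2q)}\ge cr^{-d}$ children. Give each cell mass $N^{-j}$. The resulting measure satisfies $m(B_t)\le Ct^D$, where $D=\log N/\log(1/r)\to d$ as $s\to0$.

**(U1).** For $x\in B_{6\eta}\setminus K$, define its *level* to be the last generation with a core containing $x$.

At level $j$ we have $\rho(x)\asymp r^j$. The upper bound holds because every cell meets $K$. For the lower bound, $x$ lies outside all cores of generation $j+1$, while $K$ lies in their inner halves.

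Only generations up to $j+1$ contribute near $x$. Hence $|D^iU|\le C\rho^{\beta-i}$ for $i=2,3$. Outside $B_{6\eta}$ this bound is immediate. It implies (U1).

**(U3).** Let $x\in K$ lie in the cell $Q$ of generation $j$. The matrix in parentheses in (5.3) has partial traces $\pm qA_j$. For either sign we can therefore choose a coordinate vector $e$ in block $j$ such that $z=\eta S_je$ satisfies
$$\pm\delta U^Q(x,z)=\pm D^2U^Q(x)[z,z]\ge\tfrac12\eta^2\mu^j .$$
Here we used that $x\pm z$ lie in the core, where $U^Q$ is a cubic polynomial. Since $U-U^Q=O(\mu^{j+1})$ on $Q$ and $|z|^\beta\asymp\mu^j$, (U3) follows.

**(U2).** Call $x$ *$j$-regular* if it lies in the core of a cell $Q$ of generation $j$, and in no closed cell of generation $j+2$. Points of level $j$ are $j$-regular. At a $j$-regular point,
$$D_j^2U=\Theta_j\big(A_jM_0+A_j'L_j\omega+D_j^2V_j(\omega)\big),\qquad\Delta U=\Theta_jG_j(\omega).\tag{5.6}$$
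Because $U^Q$ is harmonic, $G_j$ is a smooth compactly supported function depending only on $s$ and on $j$ modulo $q$.

Taking partial traces in (5.6) gives $P(\pm J_x)\ge c\Theta_j$ at level $j$. This is the first half of (U2).

For the second half, let $x,y\in B_{6\eta}\setminus K$. We prove the estimate for both signs of $J_x-J_y$, so the order of the two points does not matter.

*Case 1: both points are $j$-regular for some $j$.* They may lie in different cells. Let $\omega,\omega'$ be their respective coordinates. The map $L_j$ is injective and has traceless values. So (5.5) and (5.6) give
$$P(\pm(J_x-J_y))\ge c\Theta_j|\omega-\omega'|\ge C^{-1}|\Delta U(x)-\Delta U(y)|.$$

*Case 2: there is no such $j$.* The levels then differ. Suppose $x$ has the larger level $j$, and let $\zeta$ be its coordinate in its cell of generation $j$. By (5.4) and (5.5),
$$D_j^2U(x)=\Theta_j\big(D_j^2\Phi_j(\zeta)+o(1)\big).$$

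If $y$ lies in no cell of generation $j$, then $D_j^2U(y)=o(\Theta_j)$ by (5.4). The difference of the two blocks then has partial traces $(\pm q+o(1))\Theta_j$.

If $y$ lies in a cell of generation $j$, then it has level $j-1$, and its coordinate in that cell satisfies $|\zeta'|\ge6\eta$. By (5.4),
$$D_j^2U(y)=\Theta_j\big(D_j^2\Phi_j(\zeta')+o(1)\big).$$
Also $|\zeta|\le3\eta$, since otherwise both points would be $(j-1)$-regular. So (5.1) applies.

In either situation $P(\pm(J_x-J_y))\ge c\Theta_j$. By (U1), $|\Delta U(x)|+|\Delta U(y)|\le C\Theta_j$. This proves (U2).

Since $J_x$ is local, the same properties hold on $\mathbb T$. This completes the proof of Proposition 2, and hence of Theorem B. ∎
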